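\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newenvironment{vf}{\left\{\begin{array}{rcl}}{\end{array}\right.}
\DeclareMathOperator{\cost}{cost}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\id}{\mathrm{id}}

\title{Superquadratic growth of the number of limit cycles in slow-fast polynomial Li\'enard equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The published lower bounds for the number of limit cycles of generalized Li\'enard equations $\dot x=y-F(x)$, $\dot y=\epsilon G(x)$ of degree $d$ have order $d\log d$. We prove that such equations can have $c\,d^{\alpha}$ nested limit cycles, where $c>0$ and $\alpha=(3+\sqrt5)/2=2.618\dots$. In particular, no quadratic upper bound exists. Our examples are slow-fast, and their limit cycles pass near infinity. We show that compositions of $N$ M\"obius and power maps, possibly defined piecewise, can be approximated by transition maps of Li\'enard equations of degree $O(N)$. We then use a recursive trigonometric identity to find such compositions with at least a constant times $N^\alpha$ fixed points.
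\end{abstract}

\tableofcontents

\section{Introduction}\label{sec-intro}
This paper concerns the number of limit cycles of the polynomial Li\'enard equations
\begin{equation}\label{lienard}
\begin{vf}
\dot x&=&y-F(x)\\
\dot y&=&\epsilon G(x),
\end{vf}
\end{equation}
with $\deg F=n+1$, $\deg G=m$ and $\epsilon>0$. Let $L(d)$ be the supremum of this number over all equations \eqref{lienard} with $\deg F\le d$ and $\deg G\le d$. We show that $L(d)$ grows at least like $d^{(3+\sqrt5)/2}$.
\smallskip

Li\'enard equations are the standard test case for Hilbert's 16th problem (see \cite{Smale}). In the classical case $G(x)=-x$, Lins, de Melo and Pugh \cite{LMP} conjectured the upper bound $\lfloor (d-1)/2\rfloor$. This was disproved in \cite{DPR} by means of canard cycles, and examples with $d-2$ limit cycles, $d\ge6$, were given in \cite{DH}. For general $G$, the best lower bounds we have found in the literature have order $d\log d$. They are due to Han and Romanovski \cite{HR} and, in the slow-fast setting, to \'Alvarez, Coll, De Maesschalck and Prohens \cite{ACDP}. In the other direction, a nondegenerate focus of \eqref{lienard} produces $O(d^2)$ small-amplitude limit cycles \cite{CL,BZ}. Finiteness of $L(d)$ would follow from the uniform bound announced in \cite{OAI}, which we do not use.

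Our starting point is the paper \cite{DHJR} of De Maesschalck, Huzak, Janssens and Radunovi\'c. It describes \eqref{lienard} near infinity as $\epsilon\to0$ and raises the question of how many limit cycles an unbounded slow-fast cycle can produce. We work in the case $m>2n+1$ of that paper, with $m$ and $n$ odd. Our limit cycles are not of canard type: they follow the fast orbit through a very degenerate contact point and return near infinity.
\smallskip

The construction has two parts. In the first part we unfold the contact point into many small pieces that the orbits visit one after another. Each piece acts on the height of the orbit by an increasing map. When pieces are put in a row, the maps are composed, whereas the degrees are only added. We obtain M\"obius maps, power maps with arbitrary exponent and maps with a corner, each in bounded degree.

In the second part we look for short compositions of these maps with many fixed points. A Chebyshev polynomial oscillates on an interval, but outside this interval it is a sum of two real powers, whatever its degree. We take $q$ rotated copies of such a polynomial on the circle, so that the intervals of oscillation tile the circle. Most Fourier modes cancel in the sum of the copies. The oscillating parts can therefore be written in terms of real powers and a short trigonometric sum. The same argument applies to that sum, and the resulting recursion gives the exponent $(3+\sqrt5)/2$.
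\smallskip

Several of these ideas have precedents. Compositions of translations and power maps arise as limits of return maps near multi-layer canard cycles in the work of Dumortier and Roussarie \cite{DR}. Liu, Qin and Sun \cite{LQS} recently found such compositions of length $N$ with about $N^{1.11}$ fixed points, and realized them in planar polynomial vector fields by means of polycycles. We follow them in separating a one-dimensional problem from a realization problem, in using saddles to produce powers, and in working with first variations of compositions. Lundberg \cite{Lundberg} used Poisson integrals to obtain a quartic lower bound for general planar polynomial vector fields. These two results do not concern Li\'enard equations. Averaging a high power over roots of unity is a known device from Waring's problem for polynomials, used by Molluzzo and by Newman and Slater (see \cite{NS}). Chebyshev polynomials of a circular arc are classical (see \cite{BE}).
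\smallskip

Throughout the paper $C$ denotes a positive absolute constant that may change from line to line. A function has $Z$ \emph{sign changes} if it takes nonzero values of alternating signs at some points $y_0<\dots<y_Z$. The pull-back of a vector field $v=f(y)\partial_y$ by a map $\psi$ is $\psi^*v=\frac{f(\psi(t))}{\psi'(t)}\partial_t$.
\smallskip

Section \ref{sec-statement} contains the statements. Section \ref{sec-passage} treats the passage along the fast orbit, and Section \ref{sec-osc} the one-dimensional problem. The theorems are deduced in Section \ref{sec-proofs}. The return near infinity is studied in Appendix \ref{appendix}.

\section{Motivation and statement of results}\label{sec-statement}
For an even integer $K\ge2$, consider the layer equation
\begin{equation}\label{layer}
\begin{vf}
\dot x&=&y+x^K\\
\dot y&=&0.
\end{vf}
\end{equation}
Its curve of singularities $y=-x^K$ has a contact point of order $K$ at the origin. The line $y=0$ consists of this point and two unbounded fast orbits. We perturb \eqref{layer} inside the family \eqref{lienard}. There are only $O(K)$ parameters, so an argument that spends one parameter on each limit cycle gives a linear bound. Our main result shows that the number of limit cycles can be much larger. We write
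\[
\gamma=\frac{3-\sqrt5}{2},\qquad \alpha=3-\gamma=\frac{3+\sqrt5}{2}.
\]

\begin{theorem}\label{thm-1}
There exists $c>0$ such that
\[
L(d)\ge c\,d^{\alpha}
\]
for all sufficiently large $d$. More precisely, for each such $d$ there is an even $K$, with $3K-1\le d$, having the following property. For every $\delta>0$ there is an equation \eqref{lienard}, with $\deg F=K$ and $\deg G=3K-1$, whose coefficients are $\delta$-close to those of \eqref{layer} and which has at least $c\,d^\alpha$ nested limit cycles, each of diameter greater than $1/\delta$.
\end{theorem}
The proof is given in Section \ref{proof-1}.

\begin{remark}
The number of limit cycles of \eqref{lienard} is therefore not $O(mn)$. Its order of growth is strictly larger than that of the number of small-amplitude limit cycles at a nondegenerate focus.
\end{remark}

Theorem \ref{thm-1} follows from two results about maps of the line. A \emph{simple map} is the restriction to an open interval of a real M\"obius transformation without a pole there, or of a power $y\mapsto y^\lambda$, with $y>0$ and $\lambda\ne0$. Simple maps may be decreasing. A \emph{word} of length $l\ge1$ is a composition of $l$ simple maps, defined on an open interval. The inverse of a word is a word of the same length.

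A \emph{piecewise word} is an increasing homeomorphism of $\R$ that is given by a word on each component of the complement of a finite set. Its length is the sum of the lengths of these words. We denote by $\W_N$ the set of compositions of piecewise words of total length at most $N$, with $\W_0=\{\id\}$.

\begin{theorem}\label{thm-2}
Suppose that $\Phi\in\W_N$ and that $\Phi-\id$ has $Z\ge1$ sign changes. Then there is an even $K\le CN$ such that, for every $\delta>0$, some equation \eqref{lienard} with $\deg F=K$, $\deg G=3K-1$ and coefficients $\delta$-close to those of \eqref{layer} has at least $Z$ nested limit cycles of diameter greater than $1/\delta$.
\end{theorem}
The proof is given in Section \ref{proof-2}. It is essential that the degree does not depend on the size of the exponents $\lambda$ occurring in $\Phi$.

\begin{theorem}\label{thm-3}
There exists $c>0$ such that, for all sufficiently large $N$, there is $\Phi\in\W_N$ for which $\Phi-\id$ has at least $cN^\alpha$ sign changes.
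\end{theorem}
The proof is given in Section \ref{proof-3}.

\begin{remark}
We do not decide whether $L(d)$ is bounded by a power of $d$, and we do not claim that $\alpha$ is optimal. By Theorem \ref{thm-2}, any improvement of Theorem \ref{thm-3} carries over to $L(d)$. Our equations have many saddles, so the construction does not cover the classical case $G(x)=-x$.
\end{remark}

\section{Passage maps and rapidly oscillating vector fields}

\subsection{Passage along the fast orbit}\label{sec-passage}

\subsubsection{Blocks and their composition}
Let $u$ be a real polynomial of even degree $K\ge2$ with positive leading coefficient, and let $b,g$ be real polynomials of degree at most $K-2$. In the region $u(x)+y>0$ we consider
\begin{equation}\label{scalar}
\frac{dy}{dx}=\frac{b(x)y+g(x)}{u(x)+y}.
\end{equation}
With $r=1/x$ this becomes
\[
\frac{dy}{dr}=-\frac{r^{K-2}\big(b(1/r)y+g(1/r)\big)}{r^Ku(1/r)+r^Ky},
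\]
which is analytic near the line $r=0$. Thus \eqref{scalar} is regular up to $x=\pm\infty$, and for each $y_-\in\R$ exactly one solution tends to $y_-$ as $x\to-\infty$. If this solution exists for all $x$ and has a finite limit $y_+$ at $+\infty$, we put $S(y_-)=y_+$. We call $S$ the \emph{passage map}. Its domain is open, it is analytic, and $S'>0$. The transition map from $x=-R_1$ to $x=R_2$ tends to $S$ as $R_1,R_2\to\infty$, uniformly on compact subsets of the domain.

When $b=0$ we call $(u,g)$ a \emph{block} of degree $K$. Then \eqref{scalar} describes the orbits of the Li\'enard equation
\[
\dot x=y+u(x),\qquad \dot y=g(x).
\]
Rescaling $x$ makes $u$ monic without changing $S$.

Let $\phi$ be a continuous, strictly increasing map on an open interval. We write $\cost(\phi)\le K$ if, on every compact subinterval, $\phi$ is a uniform limit of passage maps of blocks of degree at most $K$, defined on that subinterval. This inequality is preserved under locally uniform limits, also when the domains of the approximating maps only exhaust the domain of $\phi$.

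The block $(u(-x),-g(-x))$ has passage map $S^{-1}$. For $\rho>0$, the block
\begin{equation}\label{rescale}
\big(\rho^{-K}u(\rho x),\ \rho^{1-2K}g(\rho x)\big)
\end{equation}
has passage map $y\mapsto\rho^{-K}S(\rho^Ky)$. Hence the cost is invariant under inversion and under conjugation by increasing linear maps.

\begin{lemma}\label{lem-glue}
We have $\cost(\phi_2\circ\phi_1)\le\cost(\phi_1)+\cost(\phi_2)$.
\end{lemma}
\begin{proof}
It suffices to treat the passage maps $S_j$ of two blocks $(u_j,g_j)$, with $u_j$ monic of degree $K_j$, on a compact interval in the domain of $S_2\circ S_1$. For small $\delta>0$ and $j=1,2$ put
\[
\delta_j=\delta^{1/K_j},\qquad X_j=\frac{x-j}{\delta_j},\qquad U_j=\delta\,u_j(X_j).
\]
Then $U_j\to(x-j)^{K_j}$ as $\delta\to0$. We define a block of degree $K_1+K_2$ by
\[
u=U_1U_2,\qquad g=\delta^2\left(\frac{g_1(X_1)}{\delta_1}U_2+\frac{g_2(X_2)}{\delta_2}U_1\right),
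\]
and use the coordinate $Y=y/\delta$. Fix a large $R$.

For $|X_1|\le R$ we have $U_2\to1$ and $g_2(X_2)=O(\delta_2^{2}/\delta)$, so that
\[
\frac{dY}{dX_1}=\frac{g_1(X_1)U_2+O(\delta_1\delta_2)}{u_1(X_1)U_2+Y}.
\]
As $\delta\to0$, this tends to the equation of the first block. In the same way we get the second block for $|X_2|\le R$.

On the three remaining intervals of the $x$-axis we write
\[
\frac{dY}{dx}=\frac1{1+\delta Y/u}\sum_{j=1}^2\frac{g_j(X_j)}{\delta_j\,u_j(X_j)}.
\]
There $u_j(X_j)\ge\frac12|X_j|^{K_j}$, and $|x-j|\ge\frac12$ for at least one $j$. Thus $u/\delta\ge2^{-K_1-K_2-2}R^2$. For bounded $Y$ and large $R$ the first factor lies in $(0,2)$. The variation of $Y$ on these intervals is therefore at most
\[
2\sum_{j=1}^2\int_{|X|\ge R}\frac{|g_j(X)|}{u_j(X)}\,dX=O(1/R),
\]
uniformly in $\delta$. Choosing first $R$ and then $\delta$, we make the passage map, written in the coordinate $Y$, arbitrarily close to $S_2\circ S_1$. By \eqref{rescale} this is again the passage map of a block of degree $K_1+K_2$.
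\end{proof}

\subsubsection{M\"obius maps and powers}
Translations have cost at most $2$. Indeed, the passage map of the block $(x^2+a^2,\ \tau a/\pi)$ tends to $y\mapsto y+\tau$ as $a\to\infty$. The next lemma allows us to use equations \eqref{scalar} that have the invariant line $y=0$.

\begin{lemma}\label{lem-convert}
Let $T$ be the passage map of \eqref{scalar} with $K=4$ and $g=0$. Then $\cost(T)\le12$ on every open interval in its domain.
\end{lemma}
\begin{proof}
Let $J$ be a compact interval in the domain of $T$, and $J'$ a bounded open interval containing $J\cup T(J)$. Let $B$ be a primitive of $b$. For $\eta>0$ the pair $(u+B+\eta x^8,\,-bu)$ is a block of degree $8$. Denote its dependent variable by $z$ and its passage map by $S_\eta$. The function $y=z+B(x)$ satisfies
\begin{equation}\label{convert}
\frac{dy}{dx}=b-\frac{bu}{u+\eta x^8+y}.
\end{equation}
For $\eta=0$ this is the equation that defines $T$.

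Let $R$ be large and $y(R)\in J'$. As long as $|y|\le u/2$, we have $|dy/dx|\le3|b|$, and hence $y=O(x^3)$ for $x\ge R$. Since $\deg u=4$, the inequality $|y|<u/2$ persists for all $x\ge R$, uniformly in $\eta$. For $\eta>0$ the derivative $dz/dx$ is then integrable, so $z(+\infty)$ exists. The $y$-derivative of the right-hand side of \eqref{convert} is bounded by $4|b|/u=O(x^{-2})$. Thus the map $y(R)\mapsto z(+\infty)$ has derivative $1+O(1/R)$ on $J'$, and differs there by $O(1/R)$ from a translation $\tau_+$. Likewise $y(-R)\mapsto z(-\infty)$ differs by $O(1/R)$ from a translation $\tau_-$.

Taking $R$ large and then $\eta$ small, we make $\tau_+^{-1}\circ S_\eta\circ\tau_-$ arbitrarily close to $T$ on $J$. Lemma \ref{lem-glue} gives the bound $2+8+2$.
\end{proof}

\begin{lemma}\label{lem-mobius}
Every increasing M\"obius map has cost at most $C$ on any open interval that does not contain its pole.
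\end{lemma}
\begin{proof}
For $a>1$ and $\beta\in\R$ put
\[
u=(1+x^2)(a^2+x^2),\qquad E=e^{\beta(\arctan x-\pi/2)},\qquad \mu=\frac{1+x^2}{a^2+x^2}\,E,
\]
\[
b=u\frac{\mu'}{\mu}=2(a^2-1)x+\beta(a^2+x^2).
\]
Let $T$ be the map of Lemma \ref{lem-convert} for these $u$ and $b$.

\paragraph{(a) Affine maps.} We have $T(0)=0$ and $T'(0)=\exp\int_\R b/u\,dx=e^{\pi\beta}$. Thus $T(sy)/s\to e^{\pi\beta}y$ as $s\to0^+$. All increasing linear maps have cost at most $12$, and all increasing affine maps have cost at most $14$.

\paragraph{(b) The map $y/(1+y)$.} Positive solutions exist for all $x$ and have positive finite limits, because $|y'/y|\le|b|/u$. Take $\beta=\sqrt{\log a}$ and let $a\to\infty$. Put
\[
w=\frac{a^4}{2\log a}\,\frac{\mu}{y},\qquad \omega=\frac{wy}{u}=\frac{E}{2\log a\,(1+x^2/a^2)^2}.
\]
Then $0<\omega\le1/(2\log a)$, and a direct computation gives
\[
\frac{dw}{dx}=\frac{\omega b/u}{1+\omega/w},\qquad
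\frac{\omega b}{u}=\frac{\beta\omega}{1+x^2}+\frac{1-a^{-2}}{\log a}\,\frac{E\,x}{(1+x^2)(1+x^2/a^2)^3}.
\]
The integral of the first term of $\omega b/u$ tends to $0$. For the second term we use
\[
\int_0^\infty\frac{x\,dx}{(1+x^2)(1+x^2/a^2)^3}=\log a+O(1).
\]
The interval $[0,\beta^2]$ contributes $o(\log a)$ to this integral. Moreover, $E\to1$ uniformly for $x\ge\beta^2$, and $E\to0$ uniformly for $x\le0$. Hence the integrals of the positive and negative parts of $\omega b/u$ tend to $1$ and $0$, respectively.

If $w(-\infty)$ is kept in a compact subset of $(0,\infty)$, it follows that $w$ stays away from $0$, that $\omega/w\to0$ uniformly, and that $w(+\infty)-w(-\infty)\to1$. At each end, $1/w$ is a constant multiple of $y$. After composition with linear maps on both sides, $T$ therefore tends to $y/(1+y)$ on $(0,\infty)$. This map has bounded cost.

\paragraph{(c) The general case.} Let $\iota(y)=-1/y$. By (b) and the identity $y/(1+y)=1+\iota(1+y)$, the map $\iota$ has bounded cost on $(1,\infty)$. Since $\iota(y)=s\,\iota(sy)$, letting $s\to\infty$ gives the same on $(0,\infty)$. Inversion gives it on $(-\infty,0)$. Every increasing M\"obius map that is not affine is obtained by composing $\iota$ with increasing affine maps on both sides.
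\end{proof}

\begin{lemma}\label{lem-power}
For every $\lambda>0$ the map $y\mapsto y^\lambda$ has cost at most $C$ on $(0,\infty)$.
\end{lemma}
\begin{proof}
Put $\nu=\lambda^{-1/2}$ and take the block $u=x^4+(\nu-\nu^{-1})x$, $g=x$. The origin is a hyperbolic saddle with eigenvalues $\nu$ and $-\nu^{-1}$ and eigenvectors $(\nu,1)$ and $(-\nu^{-1},1)$. Near the origin, the two separatrices in $y>0$ and the sector between them lie in the region $u+y>0$.

Along the unstable one we have $x>0$, and
\[
\frac{d}{dx}(u+y)=u'+\frac{x}{u+y}
\]
is positive when $u+y$ is small. So $u+y$ stays away from $0$ on compact subintervals of $(0,\infty)$, and the separatrix is a graph over the whole half-line. It has a finite limit $y_+$, because $0<dy/dx\le x/u$ for large $x$. Replacing $(x,\nu)$ by $(-x,\nu^{-1})$, we see that the stable separatrix has a finite limit $y_-$ at $-\infty$.

A hyperbolic saddle of a smooth planar vector field is $C^1$-linearizable \cite{Hartman}. Its Dulac map is thus asymptotic to a positive multiple of $s^{\lambda}$, where $\lambda=\nu^{-1}/\nu$ is the hyperbolicity ratio. The remaining transitions are diffeomorphisms. Hence
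\[
S(y_-+s)=y_++As^\lambda(1+o(1)),\qquad s\to0^+,
\]
for some $A>0$. It follows that $(S(y_-+sy)-y_+)/(As^\lambda)\to y^\lambda$. We conclude by Lemmas \ref{lem-glue} and \ref{lem-mobius}.
\end{proof}

\subsubsection{Piecewise words}
\begin{lemma}\label{lem-words}
If $\Phi\in\W_N$ and $N\ge1$, then $\cost(\Phi)\le CN$.
\end{lemma}
\begin{proof}
We use Lemma \ref{lem-glue} repeatedly.

\paragraph{(a) Increasing words.} Write each negative power as a positive power composed with $1/y$. Then insert pairs of reflections $y\mapsto-y$ between the factors to make each factor increasing. Every factor is now an increasing M\"obius map, a positive power, or a map $-(-y)^\lambda=\iota(\iota(y)^\lambda)$ with $y<0$ and $\lambda>0$. An increasing word of length $l$ therefore has cost at most $Cl$.

\paragraph{(b) Corners.} The map $e^y=\lim_{\lambda\to\infty}(1+y/\lambda)^\lambda$ and its inverse have bounded cost. For $r>0$,
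\[
\lim_{\lambda\to\infty}\frac1\lambda\log\big((1+e^{\lambda y})^r-1\big)=\begin{cases}y,&y\le0,\\ ry,&y\ge0.\end{cases}
\]
The convergence is locally uniform, since the functions are monotone and the limit is continuous. So increasing piecewise affine homeomorphisms with at most two corners have bounded cost.

\paragraph{(c) Extension by translations.} Let $\psi$ be an increasing word of length $l$ and $[y_1,y_2]$ an interval in its domain. Let $\hat\psi$ be the homeomorphism of $\R$ that equals $\psi$ on $[y_1,y_2]$ and has slope $1$ elsewhere. Let $P_\delta$ be the identity on $[y_1,y_2]$, extended with slope $\delta$ on both sides. Let $\tilde P_\delta$ be the identity on $[\psi(y_1),\psi(y_2)]$, extended with slope $1/(\delta\psi'(y_1))$ on the left and $1/(\delta\psi'(y_2))$ on the right. Then $\tilde P_\delta\circ\psi\circ P_\delta\to\hat\psi$ locally uniformly as $\delta\to0$. Hence $\cost(\hat\psi)\le Cl$.

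\paragraph{(d) Piecewise words.} Let $\phi$ be a piecewise word with intervals $I_1<\dots<I_r$. Choose compact intervals $J_i\subset I_i$. Apply (c) to $\phi$ on $J_i$ and add a constant, to get a map $\phi_i$ that is the identity to the left of $J_i$. The composition $\phi_1\circ\dots\circ\phi_r$ has derivative $\phi'$ on each $J_i$ and derivative $1$ elsewhere. After adding a constant, it tends locally uniformly to $\phi$ as the $J_i$ exhaust the $I_i$. Thus the cost of $\phi$ is at most $C$ times its length, and the lemma follows.
\end{proof}

\subsection{Rapidly oscillating vector fields on an interval}\label{sec-osc}

\subsubsection{The length of a vector field}
In this section a \emph{field} is a vector field $v=f(t)\partial_t$ on $(0,\infty)$, defined outside a finite set. We identify fields that agree outside a finite set.

We write $\ell(v)\le N$ if there is a finite set $\Sigma$ with the following property. For every finite set $E\subset(0,\infty)\setminus\Sigma$ there is a family $\Phi_s\in\W_N$, defined for small $|s|$, such that $(s,t)\mapsto\Phi_s(t)$ is $C^1$ near $\{0\}\times E$ and
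\begin{equation}\label{variation}
\Phi_0=\id\ \text{ near }E,\qquad \frac{\partial\Phi_s}{\partial s}\Big|_{s=0}=f\ \text{ on }E.
\end{equation}

\begin{lemma}\label{lem-length}
The length $\ell$ has the following properties.
\begin{enumerate}
\item $\ell(a_1v_1+a_2v_2)\le\ell(v_1)+\ell(v_2)$ for all $a_1,a_2\in\R$.
\item If $\Theta\in\W_N$ maps $(0,\infty)$ onto itself, then $\ell(\Theta^*v)\le\ell(v)+2N$.
\item Let $\psi:J\to(0,\infty)$ be a word of length $l$ on an interval $J\subset(0,\infty)$, and let $\lambda\in\R$. The field equal to $\psi^*(y^\lambda\partial_y)$ on $J$ and to $0$ elsewhere has length at most $2l+7$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first statement, compose the two families, taken at the parameters $a_1s$ and $a_2s$. For the second, use $\Theta^{-1}\circ\Phi_s\circ\Theta$ and note that $\Theta$ is a local diffeomorphism outside a finite set.

For the third, the local flow $\chi_s$ of $y^\lambda\partial_y$ is $y\mapsto(y^{1-\lambda}+(1-\lambda)s)^{1/(1-\lambda)}$, or $y\mapsto e^sy$ if $\lambda=1$. It is a word of length at most $3$. Let $\Sigma$ consist of the endpoints of $J$. Choose compact intervals $J_1,J_2\subset J$ with $E\cap J\subset\operatorname{int}J_1$ and $J_1\subset\operatorname{int}J_2$. Define $\Phi_s$ as $\psi^{-1}\circ\chi_s\circ\psi$ on $J_1$, as the identity outside $J_2$, and by affine interpolation on the two remaining intervals. For small $|s|$ this is a piecewise word of length at most $2l+3+4$.
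\end{proof}

From now on we write
\[
t=\tan\frac\theta2,\qquad 0<\theta<\pi.
\]
Fields and maps will be expressed in $\theta$, but words and lengths always refer to the coordinate $t$. For a constant $a$, the function $\tan\frac{\theta-a}2$ is a M\"obius function of $t$. From $\sin^2=\tan^2/(1+\tan^2)$ we obtain the following fact.

\begin{remark}\label{rem-trig}
On any interval where $\theta-a\notin\pi\mathbb Z$, the functions $|\sin\frac{\theta-a}2|$ and $\cos(\theta-a)$ are words in $t$ of length at most $C$.
\end{remark}

For integers $w\ge1$ and $k\ge0$ we define
\[
\Lambda(w,k)=\sup_{a_1,\dots,a_k\in\R}\ \ell\Big(\sum_{i=1}^ka_i\sin(iw\theta)\,\partial_\theta\Big).
\]
In particular $\Lambda(w,0)=0$. In the coordinate $y=2+\cos\theta$, the field in this definition is polynomial of degree at most $wk+1$. Applying Lemma \ref{lem-length} to its monomials gives
\begin{equation}\label{trivial}
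\Lambda(w,k)\le Cwk.
\end{equation}
Our goal is to improve this estimate.

\subsubsection{An averaging identity}
Let $q\ge2$ be a power of $2$, and put
\[
\theta_j=\frac{2\pi j}q,\qquad Y(\theta)=\frac{\sin(\theta/2)}{\sin(\pi/(2q))}.
\]
The function $\varphi(\theta)=2\arcsin Y(\theta)$ maps $[-\pi/q,\pi/q]$ increasingly onto $[-\pi,\pi]$. We define
\begin{equation}\label{Theta}
\Theta_q(\theta)=\theta_j+\frac1q\varphi(\theta-\theta_j)\qquad\text{for }|\theta-\theta_j|\le\frac\pi q.
\end{equation}
This is an increasing homeomorphism that fixes all multiples of $\pi/q$. We regard its restriction to $(0,\pi)$ as a map of the half-line $t>0$, and extend it by the identity to $t\le0$.

\begin{lemma}\label{lem-Theta}
We have $\Theta_q\in\W_{Cq^2}$.
\end{lemma}
\begin{proof}
Consider one of the $q$ intervals between consecutive multiples of $\pi/q$ in $[0,\pi]$, and write $\varphi=\varphi(\theta-\theta_j)$ as in \eqref{Theta}. By Remark \ref{rem-trig}, the function $\cos(\varphi/2)=\sqrt{1-Y(\theta-\theta_j)^2}$ is a word in $t$ of bounded length. Applying $y\mapsto\sqrt{(1+y)/2}$ to it $\log_2q-1$ times gives $\cos(\varphi/q)=\cos(\Theta_q-\theta_j)$. The inverse of a word from Remark \ref{rem-trig} turns this into $\tan(\Theta_q/2)$. The total length is at most $Cq\log_2q$.
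\end{proof}

The next lemma is the main step. Notice that the term $Cqk$ does not depend on $p$.

\begin{lemma}\label{lem-key}
For all integers $p,k\ge1$ and all $a_1,\dots,a_k\in\R$,
\[
\ell\Big(\Theta_q^*\sum_{i=1}^ka_i\sin(ipq\theta)\,\partial_\theta\Big)\le Cqk+\Lambda\Big(q,\Big\lfloor\frac{kp}q\Big\rfloor\Big).
\]
\end{lemma}
\begin{proof}
For an integer $M\ge1$ let $Q_M(x)=(1+x)U_{M-1}(x)$, where $U_{M-1}$ is the Chebyshev polynomial of the second kind. Then $\deg Q_M=M$ and
\begin{equation}\label{QM}
Q_M(\cos\varphi)=\sin(M\varphi)\cot\frac\varphi2,\qquad
Q_M(-\cosh\sigma)=(-1)^M\sinh(M\sigma)\tanh\frac\sigma2.
\end{equation}
Consider the $2\pi$-periodic vector field
\[
V_M=Q_M\big(1-2Y(\theta)^2\big)\tan\frac\theta2\;\partial_\theta,
\]
which is defined for $\theta\notin\pi+2\pi\mathbb Z$. Where $Y$ is a local coordinate, we have $\tan\frac\theta2\,\partial_\theta=\frac12Y\partial_Y$.

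\paragraph{(a) The region $|Y|<1$.} For $|\theta|<\pi/q$ we have $Y=\sin\frac\varphi2$. Thus $1-2Y^2=\cos\varphi$ and $\frac12Y\partial_Y=\tan\frac\varphi2\,\partial_\varphi$. By \eqref{QM},
\begin{equation}\label{inside}
V_M=\sin(M\varphi)\,\partial_\varphi.
\end{equation}

\paragraph{(b) The region $|Y|>1$.} Write $|Y|=\cosh\frac\sigma2$ with $\sigma>0$. Then $1-2Y^2=-\cosh\sigma$ and $\frac12Y\partial_Y=\coth\frac\sigma2\,\partial_\sigma$. By \eqref{QM},
\begin{equation}\label{outside}
V_M=(-1)^M\sinh(M\sigma)\,\partial_\sigma=\frac{(-1)^M}2\big(\zeta^{1+M}-\zeta^{1-M}\big)\partial_\zeta,
\end{equation}
where
\[
\zeta=e^\sigma=\frac{1+\sqrt{1-Y^{-2}}}{1-\sqrt{1-Y^{-2}}}
\]
is a word in $|Y|$ of length $4$.

\paragraph{(c) Summation of the translates.} Let $V=\sum_{i=1}^ka_iV_{ip}$. Since $Y^2$ is affine in $\cos\theta$, we have $V=P(\cos\theta)\tan\frac\theta2\,\partial_\theta$ for a polynomial $P$ of degree at most $kp$. The function
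\[
\big(P(\cos\theta)-P(-1)\big)\tan\frac\theta2=\sin\theta\,\frac{P(\cos\theta)-P(-1)}{1+\cos\theta}
\]
is a linear combination of $\sin\theta,\dots,\sin(kp\theta)$. When we add its translates by $\theta_0,\dots,\theta_{q-1}$, only the frequencies divisible by $q$ survive. Let $V^{(j)}$ be the field obtained from $V$ by substituting $\theta-\theta_j$ for $\theta$. Then, for some real numbers $b_i$,
\begin{equation}\label{trace}
\sum_{j=0}^{q-1}V^{(j)}=\sum_{i=1}^{\lfloor kp/q\rfloor}b_i\sin(iq\theta)\,\partial_\theta+P(-1)\sum_{j=0}^{q-1}\tan\frac{\theta-\theta_j}2\,\partial_\theta.
\end{equation}

Let $V^{(j)}_{\rm out}$ be equal to $V^{(j)}$ where $|Y(\theta-\theta_j)|>1$, and to $0$ elsewhere. For all but finitely many $\theta\in(0,\pi)$ there is exactly one $j\in\{0,\dots,q-1\}$ with $|Y(\theta-\theta_j)|<1$, namely the one with $|\theta-\theta_j|<\pi/q$. On that interval \eqref{Theta} gives $\Theta_q^*(\sin(ipq\theta)\partial_\theta)=q\sin(ip\varphi)\partial_\varphi$, with $\varphi=\varphi(\theta-\theta_j)$. Hence, by \eqref{inside},
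\begin{equation}\label{identity}
\frac1q\,\Theta_q^*\sum_{i=1}^ka_i\sin(ipq\theta)\,\partial_\theta=\sum_{j=0}^{q-1}V^{(j)}-\sum_{j=0}^{q-1}V^{(j)}_{\rm out}.
\end{equation}

\paragraph{(d) The length.} Fix $j$. The points where $\theta-\theta_j\in\pi\mathbb Z$ or $|Y(\theta-\theta_j)|=1$ divide $(0,\pi)$ into a bounded number of intervals. On each of them $V^{(j)}_{\rm out}$ is either zero or, by \eqref{outside} and Remark \ref{rem-trig}, a linear combination of $2k$ fields as in Lemma \ref{lem-length}.3, with $l\le C$. So $\ell(V^{(j)}_{\rm out})\le Ck$. On the same intervals, $\tan\frac{\theta-\theta_j}2\,\partial_\theta$ is the pull-back of $\frac12y\partial_y$ by $|Y(\theta-\theta_j)|$, so it has bounded length. Finally, the first sum on the right of \eqref{trace} has length at most $\Lambda(q,\lfloor kp/q\rfloor)$. The lemma now follows from \eqref{trace}, \eqref{identity} and Lemma \ref{lem-length}.1.
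\end{proof}

\subsubsection{The recursion}
\begin{lemma}\label{lem-rec}
There is an absolute constant $C_1$ such that
\[
\Lambda(w,k)\le C_1(kw^\gamma+w)
\]
for all $k\ge0$ and all $w$ that are powers of $2$.
\end{lemma}
\begin{proof}
We may assume $k\ge1$. Apply Lemma \ref{lem-length}.2 to $\Theta_q^{-1}$ and use Lemmas \ref{lem-Theta} and \ref{lem-key}. This gives
\begin{equation}\label{recursion}
\Lambda(pq,k)\le C_0(qk+q^2)+\Lambda\Big(q,\Big\lfloor\frac{kp}q\Big\rfloor\Big)
\end{equation}
for an absolute constant $C_0$, which we take larger than the constant in \eqref{trivial}. Since $2\gamma<1$, there is $w_0\ge8$ such that $16w^{2\gamma}\le w$ for $w>w_0$. Put $C_1=C_0w_0$. For $w\le w_0$ the claim follows from \eqref{trivial}.

Let $w>w_0$ and assume the claim for all smaller powers of $2$. Let $q$ be the power of $2$ with $2w^\gamma\le q<4w^\gamma$. Then $q^2\le w$, so $q\le w/2$ and $p=w/q$ is an integer. Because $(1-\gamma)^2=\gamma$, we have
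\[
\frac pq\,q^\gamma=w\,q^{\gamma-2}\le2^{\gamma-2}w^{(1-\gamma)^2}\le\frac12w^\gamma.
\]
Now \eqref{recursion} and the induction hypothesis give
\[
\Lambda(w,k)\le C_0(4kw^\gamma+w)+\frac{C_1}2(kw^\gamma+w)\le C_1(kw^\gamma+w).\qedhere
\]
\end{proof}

\section{Proof of the main results}\label{sec-proofs}

\subsection{Proof of Theorem \ref{thm-1}}\label{proof-1}
We deduce Theorem \ref{thm-1} from Theorems \ref{thm-2} and \ref{thm-3}, which are proved below. Let $C$ be the constant of Theorem \ref{thm-2} and put $N=\lfloor d/(3C)\rfloor$. For large $d$, Theorem \ref{thm-3} provides $\Phi\in\W_N$ such that the number of sign changes of $\Phi-\id$ is at least a fixed positive multiple of $d^\alpha$. Theorem \ref{thm-2} then gives the required equations, with $3K-1\le3CN\le d$. \qed

\subsection{Proof of Theorem \ref{thm-2}}\label{proof-2}
Let $\Phi-\id$ have alternating signs at $y_0<\dots<y_Z$. By Lemma \ref{lem-words} there is a block $(u,g)$ of degree $K\le CN$, with $u$ monic, whose passage map $S$ is defined on $[y_0,y_Z]$ and for which $S-\id$ has the same signs at these points. We apply \eqref{rescale} with $\rho$ large. This rescales the points $y_i$ and preserves the signs. It also brings the coefficients of $u$ and $g$ arbitrarily close to those of $x^K$ and $0$. Now consider
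\begin{equation}\label{closed}
\begin{vf}
\dot x&=&y+u(x)\\
\dot y&=&g(x)-\kappa\,u(x)^2u'(x),
\end{vf}
\end{equation}
with $\kappa>0$ small. This is an equation \eqref{lienard} with $\deg F=K$ and $\deg G=3K-1$, as close to \eqref{layer} as we wish. By Lemma \ref{lem-close} in the appendix, it has at least $Z$ nested limit cycles whose diameters tend to infinity as $\kappa\to0$. \qed

\subsection{Proof of Theorem \ref{thm-3}}\label{proof-3}
Let $q\ge2$ be a power of $2$, let $p=q\lfloor q^{1-\gamma}\rfloor$, and put
\[
v=\Theta_q^*\big(\sin(pq\theta)\,\partial_\theta\big).
\]
Lemma \ref{lem-key}, with $k=1$, and Lemma \ref{lem-rec} give
\[
\ell(v)\le Cq+\Lambda\big(q,\lfloor q^{1-\gamma}\rfloor\big)\le(C+2C_1)q.
\]
Given a large $N$, take the largest $q$ for which the right-hand side is at most $N$. Then $q\ge N/(2C+4C_1)$.

Since $\Theta_q$ is an increasing homeomorphism, $v$ has alternating signs on $pq$ consecutive intervals, apart from finitely many points. Let $E$ contain one point from each interval, chosen outside the exceptional set $\Sigma$ and so that $v\ne0$ there. Let $\Phi_s\in\W_N$ be as in \eqref{variation}. For small $s>0$, the function $\Phi_s-\id$ has the sign of $v$ on $E$. It therefore has
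\[
pq-1\ge\tfrac12q^{3-\gamma}-1=\tfrac12q^\alpha-1
\]
sign changes. \qed

\appendix
\section{The return near infinity}\label{appendix}
We show that the last term in \eqref{closed} brings the orbits back without affecting the signs of $S-\id$. The scaling $x\sim\kappa^{-1/K}$, $y\sim\kappa^{-1}$ used below is that of the family chart in \cite[Appendix A]{DHJR}.

\begin{lemma}\label{lem-close}
Let $(u,g)$ be a block of degree $K$ with $u$ monic. Suppose that its passage map $S$ is defined on $J=[y_0,y_Z]$ and that $S-\id$ has alternating nonzero signs at $y_0<\dots<y_Z$. Then, for all sufficiently small $\kappa>0$, system \eqref{closed} has at least $Z$ nested limit cycles of diameter at least $\frac12\kappa^{-1/K}$.
\end{lemma}
\begin{proof}
The implied constants may depend on $u$, $g$ and $J$.

\paragraph{(a) An auxiliary system.} Consider
\begin{equation}\label{aux}
\dot W=W+z,\qquad\dot z=-W^2,
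\end{equation}
with initial values $W=\frac18$ and $|z|\le\frac1{16}$. We claim that the orbit reaches the half-line $\{W=0,\ z<0\}$ in finite time.

Put $v=W+z$, so that $\dot v=v-W^2$. While $v>0$ we have $dv/dW=1-W^2/v<1$. Hence $v\le2W$, and therefore $dv/dW\le1-W/2$. This part of the orbit is thus bounded. As there are no singularities in $W>0$, it reaches $v=0$ in finite time. Afterwards $v$ is negative and decreasing, which proves the claim.

\paragraph{(b) The outer transition.} Put $\xi=\kappa^{1/K}x$ and $z=\kappa y$. After a rescaling of time, \eqref{closed} becomes
\begin{equation}\label{outer}
\dot\xi=z+u_\kappa(\xi),\qquad\dot z=g_\kappa(\xi)-u_\kappa(\xi)^2u_\kappa'(\xi).
\end{equation}
Here $u_\kappa(\xi)=\kappa u(\kappa^{-1/K}\xi)$ tends to $\xi^K$. The coefficients of $g_\kappa(\xi)=\kappa^{2-1/K}g(\kappa^{-1/K}\xi)$ are $O(\kappa^{1+1/K})$, because $\deg g\le K-2$. Let $\xi_-<0<\xi_+$ be the real solutions of $u_\kappa(\xi)=\frac18$.

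The limit system, $\kappa=0$, is invariant under $(\xi,t)\mapsto(-\xi,-t)$. For $\xi>0$, the substitution $W=\xi^K$ maps its orbits to those of \eqref{aux}. By (a), the orbit through $(\xi_+,z)$, $|z|\le\frac1{16}$, crosses the negative $z$-axis transversally. By symmetry it then arrives at $(\xi_-,z)$, with $\dot\xi>0$. The corresponding transition map $\Pi$ from $\xi=\xi_+$ to $\xi=\xi_-$ persists for small $\kappa$. It depends smoothly on the coefficients of $u_\kappa$ and $g_\kappa$, regarded as independent parameters.

If $g_\kappa$ is replaced by $0$, then $\Pi$ is exactly the identity. Indeed, $(W,z)=(u_\kappa(\xi),z)$ then satisfies \eqref{aux} with the right-hand side multiplied by $u_\kappa'(\xi)$. So the final point is the image of the initial point under the flow of \eqref{aux} at time $\tau=\int u_\kappa'(\xi)\,dt$. This time is small, since it vanishes for $\kappa=0$ by symmetry. Both points lie on $W=\frac18$, which is transverse to the flow at the initial point. Hence $\tau=0$. For \eqref{outer} we conclude that
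\begin{equation}\label{Pi}
\Pi(z)=z+O(\kappa^{1+1/K}).
\end{equation}

\paragraph{(c) The intermediate regions.} Let $s_0$ be large, and let $x_-<0<x_+$ be the real solutions of $u(x)=s_0$. For $x\ge x_+$ and for $x\le x_-$ we use $s=u(x)$ as the independent variable. The orbits of \eqref{closed} in these two regions satisfy
\[
\frac{dy_\pm}{ds}=\frac{-\kappa s^2+e_\pm(s)}{s+y_\pm},\qquad s_0\le s\le s_1:=\frac1{8\kappa},
\]
where $e_\pm=g/u'=O(s^{-1/K})$. If $|y_\pm|\le s/2$ and $s_0$ is large, then
\[
\Big|\frac{dy_\pm}{ds}\Big|\le2\kappa s+\frac{2|e_\pm|}s<\frac12.
\]
So solutions with $|y_\pm(s_0)|\le s_0/2$ satisfy $|y_\pm|\le s/2$ up to $s=s_1$. At that point $\xi=\xi_\pm$ and $|z|\le\frac1{16}$. The difference $\Delta=y_+-y_-$ obeys
\[
\frac{d\Delta}{ds}=\frac{\kappa s^2}{(s+y_+)(s+y_-)}\,\Delta+O(s^{-1-1/K}).
\]
The coefficient of $\Delta$ lies in $[0,4\kappa]$. Therefore, uniformly in $\kappa$,
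\begin{equation}\label{Delta}
\Delta(s_1)=A\,\Delta(s_0)+O(s_0^{-1/K}),\qquad1\le A\le e^{1/2}.
\end{equation}

\paragraph{(d) The displacement function.} For $y\in J$ consider the orbit through $(x_-,y)$. In forward time it reaches $x=x_+$ at a height $\tilde S(y)$. Choosing $s_0$ large and then $\kappa$ small makes $\tilde S$ uniformly close to $S$ on $J$. By (c) and (b), the orbit continues to $\xi=\xi_+$ and then to $\xi=\xi_-$. In backward time it reaches $\xi=\xi_-$ by (c). Let $D(y)$ be the forward height minus the backward height on $\xi=\xi_-$, measured in the coordinate $y$. By \eqref{Pi} and \eqref{Delta},
\[
D(y)=A(y)\big(\tilde S(y)-y\big)+O(s_0^{-1/K})+O(\kappa^{1/K}),\qquad A(y)\ge1.
\]
For $s_0$ large and all sufficiently small $\kappa$, the analytic function $D$ has alternating signs at $y_0,\dots,y_Z$. It thus has at least $Z$ isolated zeros, and each of them corresponds to a limit cycle.

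A closed orbit meets the transversal segment $\{x_-\}\times J$ at most once, so these limit cycles are distinct. They all turn clockwise and cross this segment, so they are nested. Each of them meets both lines $\xi=\xi_\pm$, and $\xi_+-\xi_-\to2\cdot8^{-1/K}>\frac12$. This gives the bound on the diameters.
\end{proof}

\end{document}
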